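\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\emphdef}[1]{\textbf{\emph{#1}}}
\newcommand{\NP}{\textbf{NP}}
\newcommand{\PP}{\textbf{P}}
\newcommand{\wmax}{w_{\max}}
\DeclareMathOperator{\red}{red}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{A polynomial algorithm for unweighted homotopy height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\normalsize
The \textsc{Homotopy Height} problem asks how long a curve has to become in order to sweep a combinatorial annulus or disk. It was known to be in \NP{} and to have an $O(\log n)$-approximation, and it was conjectured to be \NP-hard.

We give a deterministic algorithm that finds an optimal homotopy in time polynomial in the size of the surface and its largest edge weight. Thus the unweighted problem is in \PP, and the problem with arbitrary weights has a fully polynomial-time approximation scheme. The same holds for \textsc{Homotopic Fr\'echet distance} on a disk and for minimum height drawings of plane graphs, where a polynomial algorithm was known for trees. The exact complexity for weights written in binary remains open.
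\end{abstract}

\section{Introduction}

A homotopy deforms one curve on a surface continuously into another. Its \emph{height} is the length of the longest curve that it passes through. In the \textsc{Homotopy Height} problem, the surface is an annulus or a disk made of polygons with weighted edges, the two curves form its boundary, and we look for a homotopy of minimum height. A curve moves by crossing a face, or by growing or withdrawing a doubled edge. (Section~\ref{S:prelim} has the definitions.) The optimal height measures the similarity of two curves on a mesh. Dually, it measures how few edges a vertical line must cross in the best drawing of a plane graph.

The problem goes back to E.~Chambers and Letscher~\cite{CL09} and to Brightwell and Winkler~\cite{BW}. E.~Chambers, de Mesmay and Ophelders~\cite{CMO} proved that it is in \NP, which gives an exponential algorithm. It has been conjectured to be \NP-hard, see~\cite{BCEMO}. To our knowledge, neither a polynomial algorithm nor a constant-factor approximation was known, even for unit weights.

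\subsection{Our results}

We begin with an annulus whose edges have integer weights. We compute an optimal homotopy between its boundaries in time polynomial in the size of the annulus and the largest weight (Theorem~\ref{T:main}). So unweighted \textsc{Homotopy Height} is in \PP, and the weighted problem is not strongly \NP-hard unless $\PP=\NP$. For arbitrary weights we obtain a $(1+\varepsilon)$-approximation in time polynomial in the input size and $1/\varepsilon$ (Theorem~\ref{T:fptas}). Both results carry over to paths in a disk, to \textsc{Homotopic Fr\'echet distance} and to \textsc{Minimum Height Linear Layout} (Corollaries~\ref{C:frechet} and~\ref{C:layout}).

The algorithm builds a table of \emph{lenses}. A lens is a disk across which part of a curve can be shortened, provided that the curve may first grow by a certain \emph{slack}. New lenses are found by overlapping two old ones and shortening the result in both directions. There are two things to prove. First, a lens that is minimal for its slack is determined by a logarithmic number of bits, so the table can be kept small. Second, some optimal homotopy is assembled from minimal lenses in a way that the algorithm can discover.

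We do not settle the exact problem for weights written in binary, which could still be weakly \NP-hard. The degree of our polynomial is large, and we make no attempt to reduce it.

\subsection{Related work}

Har-Peled, Nayyeri, Salavatipour and Sidiropoulos~\cite{HNSS} gave an $O(\log n)$-approximation for disks, which was extended to annuli in~\cite{CMO}. Biedl, E.~Chambers, Eppstein, de Mesmay and Ophelders~\cite{BCEMO} showed that a variant of the problem is non-uniformly fixed-parameter tractable in the height. The closest exact result is due to Ophelders and Parsa~\cite{OP}, who gave a polynomial algorithm when the dual graph is an unweighted tree and suggested that the general case might be polynomial too. Burton et al.~\cite{Burton} solved a geometric version with point obstacles of unit weight, and Biedl, E.~Chambers, Kostitsyna and Rote~\cite{BCKR} studied a directed version on pseudoline arrangements.

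On the structural side, G.~Chambers and Liokumovich~\cite{ChL} showed that optimal homotopies can be taken to be isotopies, and E.~Chambers, G.~Chambers, de Mesmay, Ophelders and Rotman~\cite{CCMOR} showed that they can be taken to be monotone. We use both theorems. We also use the operation of retracting a homotopy onto a shortest curve, which comes from G.~Chambers and Rotman~\cite{CR} and was developed in~\cite{CCMOR,CMO}.

\subsection{Relations to rewriting and width parameters}

If curves are read as words, lenses are rewriting rules, and our algorithm is a form of Knuth--Bendix completion~\cite{KB} with a bound on the length of intermediate words. Completion need not stop after few rules in general; here planarity lets us discard all but polynomially many. Splitting a sweep at its highest point and then optimizing both sides is the idea of Gabai's thin position~\cite{Gabai}. Our result contrasts with cutwidth, where the sweep need not respect an embedding, and which is \NP-hard for unweighted planar graphs~\cite{MS}.

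\paragraph*{Outline of the paper.} Section~\ref{S:prelim} fixes the model and Section~\ref{S:structure} states the earlier theorems that we need. Section~\ref{S:lenses} introduces lenses and the surgeries on them. Section~\ref{S:algo} contains the algorithm and its analysis, and Section~\ref{S:variants} treats arbitrary weights and the variants.

\section{Preliminaries}\label{S:prelim}

\paragraph{Cross-metric surfaces.}
We use the dual description of the problem, as in~\cite{CMO}. Let $\Sigma$ be an oriented annulus with boundary curves $\gamma_0$ and $\gamma_1$. Let $G^*$ be a graph drawn on $\Sigma$, dual to the given decomposition into polygons. It has $n$ vertices, all in the interior, and $m$ edges, some of which end on $\partial\Sigma$. The components of $\Sigma\setminus G^*$ are disks, called \emphdef{cells}. In particular, $G^*$ contains a path from every vertex to $\partial\Sigma$. Until Section~\ref{S:variants}, each edge $e$ has a positive integer weight $w(e)\le\wmax$.

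A \emph{curve} is an oriented closed curve or arc in general position with $G^*$. Each crossing gives a \emphdef{letter}, which is an edge together with a direction of crossing. We write $\bar e$ for the letter opposite to $e$. The \emphdef{word} of a curve is its sequence of letters. It is cyclic for a closed curve, and an empty word remembers its cell. A word is \emphdef{reduced} if it has no subword $e\bar e$, and $\red(x)$ is the result of cancelling all such subwords in $x$. We write $\ell(x)$ for the total weight of the letters of $x$.

Homotopies of arcs fix the endpoints. A generic homotopy changes the word by finitely many \emphdef{moves}. A \emph{spike} inserts $e\bar e$ and an \emph{unspike} deletes it. A \emph{flip} passes over a vertex, to the left or to the right, and replaces a subword $p$ by $q$, where $p\bar q$ goes once around the vertex. The \emphdef{height} of a homotopy is the largest value of $\ell$ on its curves. We denote by $h$ the minimum height of a homotopy from $\gamma_0$ to $\gamma_1$.

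Two curves, or two disks, are \emphdef{equivalent} if some ambient isotopy preserving every vertex and edge of $G^*$ takes one to the other.

\paragraph{Sweeps and diagrams.}
An \emphdef{interval} $(a,b)$ is a pair of simple curves of one of two kinds: disjoint non-contractible closed curves, or arcs that meet only in their common endpoints and bound a disk. Its \emph{region} is the annulus or disk between them. A \emphdef{sweep} of $(a,b)$ is a generic homotopy from $a$ to $b$ through simple curves that fill the region and are pairwise disjoint, apart from common endpoints. It flips each vertex of the region once, always to the same side. The side of a curve that contains $a$ is \emph{behind} it and the other side is \emph{in front}. If a subarc takes part in no move during some portion of a sweep, we may draw the curves of that portion so that they share this subarc.

The \emphdef{diagram} of a disk $D$ is the plane complex dual to $G^*\cap D$. It has a \emph{node} for each component of $D\setminus G^*$, an edge for each piece of an edge of $G^*$ in $D$, and a face for each vertex in $D$. It is simply connected, and arcs in $D$ correspond to walks in it.

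\paragraph{Breaking ties.}
Number the edges $e_1,\dots,e_m$ and the vertices $v_1,\dots,v_n$, and let $\eta$ be a positive infinitesimal. We compute with polynomials in $\eta$ and compare them lexicographically. The \emphdef{length} $|x|$ of a curve is the sum of $w(e_i)+\eta^{i+1}$ over its crossings. From now on, ``shorter'' and ``shortest'' refer to $|\cdot|$. A flip over $v_j$ from $x$ to $x'$ has \emphdef{cost}
\[
\max(|x|,|x'|)+j\eta .
\]
The cost of a homotopy is the largest cost of its flips, or $-\infty$ if it has none. We write $[c]$ for the constant term of $c$. Three facts will be used throughout.

\begin{description}
\item[(P1)] Between consecutive flips, a homotopy can unspike to the reduced word and then spike to the word of the next flip. So a homotopy of cost $c$ from $x$ to $x'$ can be replaced by one with the same flips and no curve longer than $\max(c,|x|,|x'|)$.
\item[(P2)] The coefficient of $\eta$ in the cost of a flip identifies its vertex. So a sweep of a region that contains a vertex has a unique most expensive flip, its \emphdef{peak}.
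\item[(P3)] In the diagram of a disk, the shortest path between two nodes is unique. Otherwise two subpaths of equal length would form a simple cycle. They cross each edge of $G^*$ equally often, so the cycle crosses each edge an even number of times. But it surrounds a vertex, and therefore crosses a path from that vertex to $\partial\Sigma$ an odd number of times.
\end{description}

\section{Isotopies and monotonicity}\label{S:structure}

We rely on three earlier results. References to~\cite{CMO} follow the numbering of its arXiv version.

\begin{theorem}[{\cite{ChL}, in the form of \cite[Theorem 2]{CMO}}]\label{T:isotopy}
On a cross-metric surface with positive real weights, suppose that two non-contractible simple closed curves are homotopic through curves of weight at most $\lambda$. Then they are homotopic through simple curves of weight at most $\lambda$.
\end{theorem}

\begin{theorem}[{\cite{CCMOR}, in the form of \cite[Theorem 4]{CMO}}]\label{T:monotone}
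The interval $(\gamma_0,\gamma_1)$ has a sweep of height $h$.
\end{theorem}

\begin{theorem}[{\cite[Lemma 8 and Theorem 12]{CMO}}]\label{T:moves}
For any positive weights, some homotopy of height $h$ flips each vertex once and has $O(mn)$ moves.
\end{theorem}

Fix $N=O(mn)$ so that every curve of this homotopy has at most $N$ crossings. Every homotopy from $\gamma_0$ to $\gamma_1$ flips every vertex, so every edge is crossed by one of its curves. Hence $\wmax\le h\le N\wmax$.

We need Theorem~\ref{T:isotopy} for arcs and for our costs.

\begin{lemma}\label{L:isotopy}
Let $\delta$ and $\mu$ be simple arcs in a disk $D$ with the same endpoints on $\partial D$, and let $|\delta|,|\mu|\le c$. If they are homotopic in $D$ with cost at most $c$, then they are homotopic in $D$ through simple arcs with cost at most $c$.
\end{lemma}

\begin{proof}
Only finitely many comparisons matter, so we may take $\eta$ to be a small real number. Draw a small circle of weight $j\eta/2$ around each vertex $v_j$, and perform each flip inside its circle. By (P1), all curves now have weight at most $c$. Attach a band to $D$ joining the two endpoints, put an edge of weight $K>c$ across it, and close up the arcs through the band. Theorem~\ref{T:isotopy} gives an isotopy through curves of weight at most $K+c$. These cross the new edge exactly once, so cutting along it gives an isotopy of arcs in $D$. When it passes over $v_j$, the curve crosses the circle of $v_j$ at least twice. After erasing the circles, that flip therefore costs at most $c$.
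\end{proof}

\section{Retractions and lenses}\label{S:lenses}

Let $Z$ be a disk bounded by two arcs $\alpha$ and $\beta$ with common endpoints, and suppose that $\beta$ is a shortest arc in $Z$. Let $\alpha$ be a subarc of a curve $y$ of a sweep. If the sweep has endpoints, we assume that they are outside $Z$ or are the endpoints of $\alpha$. For a curve $z$ of the sweep, its \emphdef{retraction} $r(z)$ is obtained by redrawing each arc of $z\cap Z$, other than $\alpha$, parallel to $\beta$ in a thin collar of $\beta$. The following is the retraction of~\cite{CR} and~\cite[Section~4]{CMO}, except that we allow $y$ itself to cross $Z$.

\begin{lemma}\label{L:retract}
\begin{enumerate}
\item[(a)] We have $|r(z)|\le|z|$. If equality holds, then $Z$ can be \emphdef{shrunk off} $z$: it contains an equivalent disk, with the same side $\alpha$, that avoids $z\setminus\alpha$.
\item[(b)] The retractions of the curves before $y$ extend to a sweep, and so do those of the curves after $y$. One of these sweeps has $r(y)$ as an end, and the other has $r(y)$ with $\alpha$ replaced by $\beta$. Their flips are the original flips over vertices outside $Z$. A flip at the curve $z$ becomes cheaper by $|z|-|r(z)|$.
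\end{enumerate}
\end{lemma}

\begin{proof}
Since $z$ does not cross $\alpha$, each redrawn arc has both ends on $\beta$, and it is at least as long as the subarc of $\beta$ between them. If the lengths are equal, the two follow the same path by (P3), and we push $\beta$ across the arc. This proves (a).

The arcs of $z\cap Z$ form a non-crossing system of chords with ends on $\beta$, and $r(z)$ draws the same system in the collar. Moves inside $Z$ do not alter the system, and we drop them. It changes when the end of a chord slides along $\beta$, and when $z$ becomes tangent to $\beta$. A tangency creates or deletes a small chord, or splits or merges chords. We realize each change in the collar by sliding an end, or by extending or withdrawing a thin finger along $\beta$. This takes only spikes and unspikes, since the collar contains no vertex. It enlarges the swept side of $r(z)$, because the original change enlarges the swept side of $z$. Moves outside $Z$ are performed as before.
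\end{proof}

A \emphdef{lens} is a disk $L\subset\Sigma$ bounded by a \emph{long side} $\alpha$ and a \emph{short side} $\beta$, together with a sweep from $\alpha$ to $\beta$, such that
\begin{itemize}
\item $\beta$ is a shortest arc in $L$, and $|\beta|<|\alpha|$;
\item $\alpha$ is a shortest arc in the part $Q$ of $L$ that is swept before the last move;
\item in the diagram of $L$, the walks $\alpha$ and $\beta$ share no node other than their ends.
\end{itemize}
Its \emphdef{slack} $\sigma(L)$ is the cost of the sweep minus $|\alpha|$. A single unspike gives a \emph{spike lens}, of slack $-\infty$.

A spike only adds a pendant edge to the swept diagram. So the last move of a lens is a flip or an unspike, and $\beta$ has to make use of it. If this move replaces $p$ by $q$, then $\beta=\beta_1q\beta_2$, where $\beta_1$ and $\beta_2$ are paths in $Q$. The move identifies two nodes only when $q$ is empty, and the resulting node is on $\beta$.

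We call a lens \emphdef{reduced} if $\alpha$ is reduced. Then $\alpha\bar\beta$ is a simple cycle of the diagram, so the diagram is a closed disk. Each crossing of $\alpha$ is joined inside $L$, along its edge, to a vertex. It follows that no letter occurs twice in $\alpha$. Also $\sigma(L)>0$, since the first flip starts from a word that reduces to $\alpha$.

A lens $L$ is \emphdef{on} a simple curve $y$ if $\alpha$ is a subarc of $y$. Its \emphdef{barrier} on $y$ is $|y|+\sigma(L)$, and $L(y)$ is the result of replacing $\alpha$ by $\beta$. The rest of $y$ may enter $L$; if it does not, $L$ is \emphdef{clear}. The lens is \emphdef{local} if $\alpha$ omits at least one crossing of $y$. It \emph{can be placed} in a region if that region contains an equivalent lens with the same long side.

Suppose that $L$ is on a curve $y$ of a sweep of $(a,b)$ and lies in its region. (If $y$ is $a$ or $b$, we first insert a parallel copy.) Putting the moves of $L$ between the two sweeps of Lemma~\ref{L:retract}(b) gives a new sweep of $(a,b)$. We call this \emphdef{splicing} $L$. The inserted flips cost at most $|r(y)|+\sigma(L)$.

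\begin{lemma}\label{L:extract}
If a sweep of cost $c$ leads from an arc $a$ to a shorter arc, then its region contains a clear lens on $a$ with barrier at most $c$. It can be computed from the sweep in polynomial time.
\end{lemma}

\begin{proof}
Stop at the first move after which the swept region contains an arc shorter than $a$. Let $Q$ be the region swept before this move, and let $\beta=\beta_1q\beta_2$ be the shortest arc afterwards. Draw $\beta$ along the last curve at the place of the move, and retract the disk between the two. We get a sweep from $a$ to $\beta$ with the same last move.

The paths $a$, $\beta_1$ and $\beta_2$ are all shortest in $Q$. By (P3), $\beta_1$ agrees with $a$ up to their last common node, and $\beta_2$ agrees with $a$ from their first common node. Cut the region across these two nodes, along arcs without crossings, and keep the middle part. From each curve, delete its initial and final arcs up to the cuts. They are at least as long as the discarded prefix and suffix of $a$. Redraw its other arcs in the discarded parts along the cuts, as in Lemma~\ref{L:retract}. What remains is the lens.
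\end{proof}

\begin{lemma}\label{L:two}
Let $L_1$ and $L_2$ be lenses. By shrinking $L_1$, we can remove every component of $L_1\cap L_2$ that meets neither long side.
\end{lemma}

\begin{proof}
The boundary of such a component $K$ alternates between the short sides $\beta_1$ and $\beta_2$. Let $s_1$ and $s_2$ be the total lengths that they contribute. One arc $\delta$ of $\beta_2\cap\partial K$ separates $K$ from $\alpha_1$ in $L_1$. It cuts off a subarc $\delta'$ of $\beta_1$ that contains $\beta_1\cap\partial K$, so $s_1\le|\delta'|\le|\delta|\le s_2$. By symmetry $s_2\le s_1$, and hence $|\delta|=|\delta'|$. By (P3) we can push $\beta_1$ across $\delta$. This lowers the number of crossings between $\beta_1$ and $\beta_2$, and we repeat.
\end{proof}

The algorithm will handle words rather than drawings. The next two lemmas justify this.

\begin{lemma}\label{L:match}
Let $L$ be a reduced lens whose long side, as a word, is a proper subword of a simple curve $y$, or the whole word of a simple arc $y$. Then some lens equivalent to $L$ is on $y$ at that position. Likewise, every subword $e\bar e$ of $y$ is the long side of a spike lens.
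\end{lemma}

\begin{proof}
The second claim is clear. For the first, it suffices to show that the word $\alpha$ determines the order of its crossings along each edge, since that order determines a simple arc up to equivalence. No letter is repeated, so an edge is crossed at most twice, in opposite directions. Follow the earlier strand forward and the later one backward. As $\alpha$ is reduced, they separate in some cell before they meet. Their order is forced in that cell, and hence at the original edge.
\end{proof}

\begin{lemma}\label{L:realize}
Suppose that a sequence of moves of cost $c$ leads from a reduced linear word $a$ to a shorter word, and that its flips are over distinct vertices and all go to the same side. Then we can compute in polynomial time a reduced lens $L$ whose long side is a subword of $a$, with $|a|+\sigma(L)\le c$.
\end{lemma}

\begin{proof}
Write the words on successive vertical lines of a disk and join corresponding letters. Flips become vertices, and spikes and unspikes become bends. Delete closed strands without vertices. Since all flips go to the same side, the edges of this graph join its vertices, and surround them, as in $G^*$. In particular, every vertex is connected to the boundary. The vertices are distinct, so (P3) holds in this abstract disk. The vertical lines sweep it with cost at most $c$, and Lemma~\ref{L:extract} gives a reduced lens in it.

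The diagram of this lens is a closed disk. Its faces are distinct polygons of $\Sigma$, coherently oriented and glued as in $\Sigma$. So the natural map to $\Sigma$ is injective on open faces and on interior edges. It is also injective around interior nodes, since winding twice would repeat a face. Thus the interior of the diagram embeds in $\Sigma$, and removing a thin collar gives the lens.
\end{proof}

Finally, we show that any way of shortening a simple arc yields a lens. The proof adapts the zigzag argument of~\cite{CCMOR} and is organized as in Newman's lemma~\cite{Newman}.

\begin{proposition}\label{P:confluence}
Let $\delta$ and $\mu$ be simple arcs in a disk $D$ with the same endpoints on $\partial D$, and let $|\mu|<|\delta|\le c$. If they are homotopic in $D$ with cost at most $c$, then $D$ contains a clear lens on $\delta$ with barrier at most $c$.
\end{proposition}

\begin{proof}
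Consider simple arcs with these endpoints, up to equivalence. Write $x\to L(x)$ whenever $L\subset D$ is a clear lens on $x$ with barrier at most $c$. This shortens the arc, so every arc has a \emph{terminal} descendant, to which no such lens applies.

Two arcs $x$ and $x'$ joined by a sweep of cost at most $c$ have a common descendant, namely the shortest arc $z$ in their region. Indeed, retracting the disk between $z$ and $x'$ gives a sweep from $x$ to $z$. If $x$ is longer than $z$, Lemma~\ref{L:extract} gives a lens $L$ on $x$, and splicing it gives a sweep from $L(x)$ to $z$. We repeat until we reach $z$. The same applies to $x'$.

We show by induction on $|x|$ that the terminal descendant of $x$ is unique. Let $x\to x_1$ and $x\to x_2$ by lenses $L_1$ and $L_2$. By the previous paragraph and the induction hypothesis, it suffices to connect $x_1$ to $x_2$ by sweeps of cost at most $c$ whose ends are all shorter than $x$. If the lenses are on opposite sides of $x$, together they form one such sweep. Otherwise, by Lemma~\ref{L:two}, we may assume that every component of $L_1\cap L_2$ meets a long side. The lenses are clear, so such a component contains the common subarc of the two long sides, and there is at most one. Thus $L_1\cup L_2$ is the region between $x$ and a simple arc $x_{12}$. Retracting $L_1$ turns the sweep from $x$ to $x_2$ into a sweep from $x_1$ to $x_{12}$, and $|x_{12}|\le|x_2|<|x|$. Symmetrically, there is a sweep from $x_2$ to $x_{12}$.

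Lemma~\ref{L:isotopy} gives an isotopy from $\delta$ to $\mu$, and each of its moves is a sweep of cost at most $c$. So $\delta$ and $\mu$ have the same terminal descendant. It is shorter than $\delta$, so $\delta$ is not terminal.
\end{proof}

\section{Computing homotopy height in polynomial time}\label{S:algo}

Call a reduced lens $L$ \emphdef{minimal} if no lens of slack at most $\sigma(L)$ has a proper subword of the long side of $L$ as its own long side. We first show that a table of polynomial size can hold all minimal lenses. We then describe how the table is filled, and prove that it receives enough of them.

\paragraph{Comparing lenses.}
Choose integers $\omega(e)=-\omega(\bar e)$ that sum to $1$ around every vertex. Routing one unit of flow from each vertex to $\partial\Sigma$ achieves this with $|\omega(e)|\le n$. The \emph{area} $A(x)$ of a word is the sum of $\omega$ over its letters. A flip changes it by $\pm1$, according to its side.

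The \emphdef{key} of a reduced lens $L$ with long side $\alpha$ consists of
\begin{itemize}
\item the side of $\alpha$ on which $L$ lies, and the first and last letters of $\alpha$;
\item the integers $\ell(\alpha)$, $A(\alpha)$ and $[\sigma(L)]$;
\item the vertex flipped at the peak of $L$.
\end{itemize}
Let $L$ and $L'$ have the same key and different words $\alpha$ and $\alpha'$. Neither word is a prefix of the other, since their last letter occurs only once in each. After their common prefix they leave a cell in different directions. We say that the one that turns toward the side of the lenses is \emphdef{inside} the other at the start. The same notion at the end is defined by reversing both words.

We say that $L$ \emphdef{beats} $L'$ if $\alpha'$ is inside $\alpha$ at both ends, or if neither is inside the other at both ends and $\sigma(L)<\sigma(L')$. When $\alpha=\alpha'$, the smaller slack wins.

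Suppose that $\alpha$ is inside $\alpha'$ at the start. Follow $\alpha$ in the diagram of $L'$. It runs along $\alpha'$ and then leaves by an interior edge. Stop at the first boundary node that it reaches after that, and call this prefix the \emphdef{entrance} of $\alpha$. The last letter of $\alpha$ is crossed by $\alpha'$, so it is not an interior edge. Hence the entrance exists and is a proper prefix. Let $Q'$ be the part of $L'$ swept before its last move. That move only adds a face along the short side $\beta'$, or glues two copies of an edge leading to $\beta'$. So the entrance is also a walk in the diagram of $Q'$.

\begin{lemma}\label{L:entrance}
Let $\pi$ be the entrance of $\alpha$ in $L'$. There is a lens $M$ of slack at most $\sigma(L')$ whose long side is a subword of $\pi$. Moreover, either $M\subset Q'$, or $\pi$ ends on $\beta'$ and $M$ lies in the part of $L'$ between $\pi$ and $\beta'$.
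\end{lemma}

\begin{proof}
Write $\sigma'=\sigma(L')$. The disk $Q'$ is swept by arcs $y_t$, $t\in[0,1]$, with $y_0=\alpha'$. We first prove the following.
\begin{quote}
$(*)$ If an arc $\delta\subset Q'$ has both ends on $y_0$, or both on $y_1$, then it is homotopic in $Q'$ to the subarc of that curve between its ends, with cost at most $|\delta|+\sigma'$.
\end{quote}
Suppose that the ends are on $y_1$; the other case is symmetric. We may assume that $t$ is piecewise strictly monotone along $\delta$. Split $\delta$ at a point where $t$ is smallest. By the mountain climbing theorem~\cite{Whittaker}, two points $s$ and $s'$ can travel from there to the two ends, one on each half, while always having the same value of $t$. At each moment, replace the subarc $\delta[s,s']$ by $y_t[s,s']$. This gives the homotopy. Each of its flips is a flip of the sweep, performed in another context. Its cost is at most
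\[
|\alpha'|+\sigma'-\bigl|y_t\setminus y_t[s,s']\bigr|+|\delta|-\bigl|\delta[s,s']\bigr| .
\]
The pieces $y_t\setminus y_t[s,s']$ and $\delta[s,s']$ together join the ends of $\alpha'$ in $Q'$, so their lengths sum to at least $|\alpha'|$. This proves $(*)$.

If $\pi$ ends on $\alpha'$ in the diagram of $Q'$, let $\delta$ be its part after leaving $\alpha'$. Otherwise it ends on $\beta'$ and on $y_1$, and we let $\delta=\pi$. In both cases $\delta$ can be drawn as a simple arc, because its interior part is a subarc of $\alpha$ and avoids the boundary nodes. Let $\mu$ be the shortest arc in $Q'$ with the same ends. If $|\mu|<|\delta|$, apply $(*)$ to both arcs. Proposition~\ref{P:confluence} then gives $M\subset Q'$.

Now suppose that $\delta$ is shortest in $Q'$. By (P3) it does not end on $\alpha'$, so $\delta=\pi$. Let $\beta''$ be the prefix of $\beta'$ with the same end. It is shortest in $L'$ and does not begin as $\pi$ does, so $|\beta''|<|\pi|$. Therefore $\beta''$ uses the last move of $L'$. Follow the homotopy $(*)$ by that move, whose cost obeys the same estimate. Proposition~\ref{P:confluence}, applied in $L'$, gives a clear lens $M$ on $\pi$. The side of $\pi$ away from $\beta''$ lies in $Q'$, where $\pi$ is shortest. So $M$ lies between $\pi$ and $\beta''$.
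\end{proof}

\begin{lemma}\label{L:wins}
A minimal lens $L$ beats every reduced lens $L'$ with the same key and a different long side.
\end{lemma}

\begin{proof}
If $\alpha$ is inside $\alpha'$ at one end, Lemma~\ref{L:entrance} and minimality give $\sigma(L')>\sigma(L)$. It remains to show that $\alpha$ is not inside $\alpha'$ at both ends. Suppose that it is. Let $u$ and $v$ be the endpoints of $\alpha'$, let $\pi_1$ and $\pi_2$ be the entrances from $u$ and from $v$, and let $M_1$ and $M_2$ be the lenses of Lemma~\ref{L:entrance}.

We claim that $\alpha$ is a walk from $u$ to $v$ in the diagram of $Q'$. If $\pi_1$ and $\pi_2$ overlap in $\alpha$, then their interior parts coincide, since each is a maximal run through the interior of $L'$. The claim follows in this case. So suppose that they do not overlap.

We have $\sigma(L)<\sigma(M_i)\le\sigma(L')$. Since the keys are equal, $\sigma(L)$ and $\sigma(L')$ agree in their constant and linear terms, and so does $\sigma(M_i)$. By (P2), both $M_1$ and $M_2$ contain the vertex $g$ recorded in the key.

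If $M_i\subset Q'$, put $Y_i=M_i$ and $X_i=\pi_i\cup\partial M_i$. Otherwise let $Y_i$ be the part of $L'$ between $\pi_i$ and $\beta'$, and put $X_i=\pi_i$. The set $X_i\subset Q'$ is connected and contains the frontier of $Y_i$ in $L'$. Also $g\in Y_1\cap Y_2$, $u\in X_1\setminus Y_2$ and $v\in X_2\setminus Y_1$. If $X_1$ and $X_2$ were disjoint, then $X_2$ would miss $Y_1$, and $X_1$ would miss $Y_2$. The first fact gives $Y_1\subset Y_2$, which contradicts the second. So $X_1$ and $X_2$ share a node $z$ of $Q'$.

Let $d$ denote $\ell$-distance in $Q'$. We can reach $z$ from $u$ along $\pi_1$ and, if necessary, the short side of $M_1$. Hence $d(u,z)\le\ell(\pi_1)$, with equality only if $z$ is the end of $\pi_1$. The same holds for $v$ and $\pi_2$. Thus
\[
\ell(\alpha')\le d(u,z)+d(z,v)\le\ell(\pi_1)+\ell(\pi_2)\le\ell(\alpha)=\ell(\alpha').
\]
Equality holds throughout. So the two entrances meet at $z$ and together make up $\alpha$, which proves the claim.

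Since $\ell(\alpha)=\ell(\alpha')=d(u,v)$, the walk $\alpha$ is a simple path. It differs from the boundary path $\alpha'$, so the two enclose at least one vertex, and all enclosed vertices are on the same side of $\alpha'$. Hence $A(\alpha)\ne A(\alpha')$, contradicting the equality of the keys.
\end{proof}

\paragraph{The algorithm.}
Fix an integer $H$; we decide whether $h\le H$. The algorithm keeps a \emphdef{table} that contains all spike lenses, and at most one reduced lens for each key. A lens is stored as its two words and its list of flips. When a lens is \emph{offered}, it is stored if its key is vacant or if it beats the current occupant. By Lemma~\ref{L:wins}, once a minimal lens has been offered, the table always contains a lens with the same long side and no greater slack. That lens is minimal too.

A \emphdef{link} is a homotopy between two reduced words, which may be linear or cyclic. If the long side of a reduced lens $L$ occurs in a word $x$, then applying $L$ gives a link from $\red(x)$ to $\red(L(x))$, of cost $|x|+\sigma(L)$. We use three kinds of links.
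\begin{enumerate}
\item A \emph{flip link} joins $\red(p)$ to $\red(q)$, for a flip that replaces the whole word $p$ by $q$.
\item Let $x$ be a word, not necessarily reduced, whose letters are covered by occurrences of two long sides from the table. Applying one of these two lenses, if it is reduced, gives a \emph{seed link}.
\item Let $x$ be a reduced word. Among the lenses of the table whose long side is a proper subword of $x$, apply one of least slack, with ties broken in a fixed way. This gives the \emph{successor link} with \emph{source} $x$. Its other end, the \emph{successor} of $x$, is shorter than $x$.
\end{enumerate}
Links of cost $c$ with $[c]>H$ are ignored. The \emph{roots} are $\red(\gamma_0)$, $\red(\gamma_1)$, and the ends of all flip links and seed links. The \emphdef{link graph} consists of the roots, the flip links, the seed links, and the first $n$ successor links on the way from each root. All flips of a link go to the same side, and traversing it backward exchanges the sides. A path is \emph{one-sided} if all its flips go to the same side.

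The algorithm performs $H$ \emphdef{rounds}. Each round builds the link graph of the current table. It then considers every two linear words $a$ and $b$ of this graph with $|b|<|a|$, and each of the two sides. If there is a one-sided path from $a$ to $b$ for that side, it finds one of least cost. If this path flips no vertex twice, it offers the lens given by Lemma~\ref{L:realize}.

After the last round, the algorithm builds the link graph once more. It accepts if $\ell(\gamma_0),\ell(\gamma_1)\le H$ and the graph has a path from $\red(\gamma_0)$ to $\red(\gamma_1)$.

\paragraph{Convex intervals.}
The \emph{cost} of an interval is the least cost of a sweep of it, and a sweep of that cost is \emph{optimal}. An interval of cost $c$ is \emphdef{convex} if every local lens of barrier at most $c$, on any curve of any optimal sweep, can be placed in its region. The interval $(\gamma_0,\gamma_1)$ is convex, as its region is all of $\Sigma$.

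A \emphdef{local step} is a portion of a sweep during which a subarc $F$ with at least one crossing does not move. For arcs, we require $F$ to be an initial or a final subarc. We draw the curves of the step so that they share $F$. Deleting $F$ gives an interval of arcs, and lowers the constant term of the cost by at least $1$.

In the next two lemmas, $(a,b)$ is a convex interval of cost $c>-\infty$.

\begin{lemma}\label{L:peak}
Consider an optimal sweep whose peak is at the vertex $g$, and let $z^*$ be its curve through $g$. Let $M$ be a local lens on a curve $y$ of the sweep, placed in the region.
\begin{enumerate}
\item[(a)] If the barrier of $M$ is less than $c$, then $g\notin M$ and $M$ can be shrunk off $z^*$.
\item[(b)] If the barrier of $M$ equals $c$, then $g\in M$ and $M$ can be shrunk until it is clear.
\end{enumerate}
\end{lemma}

\begin{proof}
Splice $M$. In case (a), every flip other than the old peak now costs less than $c$. By optimality, the old peak survives with the same cost. So $g\notin M$, and $z^*$ is not shortened. In case (b), $g\in M$ by (P2), so the old peak disappears. By optimality, the inserted flips still have cost $c$, and hence $|r(y)|=|y|$. In both cases we conclude by Lemma~\ref{L:retract}(a).
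\end{proof}

\begin{lemma}\label{L:step}
Suppose that some optimal sweep has a local step containing its peak. Among all such steps, choose one that minimizes the length of its longer end, and then the length of its shorter end. Let $F$ be its fixed subarc and $x$ its longer end. Exchanging $a$ and $b$ if necessary, assume that $x$ comes first.
\begin{enumerate}
\item[(a)] Every lens of barrier at most $c$ on a curve of the step, whose long side avoids $F$, can be placed in the region of the step, away from $F$. Deleting $F$ from the step gives a convex interval.
\item[(b)] Every local lens of barrier less than $c$, on a curve of a sweep of $(a,x)$ of cost less than $c$, can be placed in the region of $(a,x)$. In particular, $(a,x)$ is convex.
\item[(c)] Every local lens $L$ on $x$ of barrier $c$ can be placed so that it is clear and in front of $x$. Some optimal sweep passes through $x$ and $L(x)$, and the interval $(L(x),b)$ is convex and has cost less than $c$.
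\end{enumerate}
\end{lemma}

\begin{proof}
In each part we first place the lens in the region of $(a,b)$, by convexity.

(a) By Lemma~\ref{L:peak}, the lens can be shrunk off the peak curve or off the rest of its own curve. Both contain $F$. Splicing it therefore gives an optimal sweep in which the retracted step is again local and contains the peak. By the choice of the step, neither end gets shorter. So the lens can be shrunk off both ends, as required. The argument applies equally to any other optimal sweep of the step with $F$ fixed, which gives convexity.

(b) Follow the given sweep by the step and by the rest of the optimal sweep. By Lemma~\ref{L:peak}(a), the lens can be shrunk off the peak curve, and thus off $F$. As in (a), splicing it does not shorten $x$, so it can be shrunk off $x$.

(c) By Lemma~\ref{L:peak}(b), $L$ is clear and contains $g$, so it is in front of $x$. Splicing it gives an optimal sweep through $x$ and $L(x)$ whose peak is in $L$. Hence $(L(x),b)$ has cost less than $c$. Replace the rest of the sweep by any optimal sweep of $(L(x),b)$, and let $M$ be a local lens of barrier less than $c$ on one of its curves. We may assume that the long side of $M$ is strictly in front of $L(x)$, so that it avoids $L$. By Lemma~\ref{L:peak}(a), we can shrink $M$ until it is in front of the peak curve. It then avoids the long side of $L$ and the part of $L(x)$ outside $L$. By Lemma~\ref{L:two}, we can shrink $M$ off $L$, and then it is in front of $L(x)$.
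\end{proof}

\paragraph{Completeness of the table.}
Call the table \emphdef{$k$-complete} if the following holds for every convex interval of arcs that contains a vertex and has cost $c$ with $[c]\le k$. The table contains a spike lens or a minimal lens whose long side is a subword of the longer end, and whose barrier there is at most $c$. This property persists under further offers. The initial table is $0$-complete, since every flip has $[c]\ge1$.

\begin{lemma}\label{L:links}
Let the table be $(k-1)$-complete, where $k\le H$. Let $(a,b)$ be a convex interval of cost $c$ with $[c]\le k$. Then there is a one-sided sequence of links of cost at most $c$ from $\red(a)$ to $\red(b)$, which flips exactly the vertices of the region, once each.
\end{lemma}

\begin{proof}
We use induction on the number of vertices in the region. If there are none, then $\red(a)=\red(b)$. Otherwise, we find a link across the peak such that the intervals before and after it are convex. These have fewer vertices and smaller cost, so this suffices.

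If no optimal sweep has a local step containing its peak, then the peak involves every crossing of its curve, and it is a flip link. The intervals before and after it are convex by Lemma~\ref{L:peak}(a).

Otherwise take $x$ and $F$ as in Lemma~\ref{L:step}. By part (a) and $(k-1)$-completeness, the table has a lens $L^+$ on $x$ that avoids $F$ and has barrier at most $c$. Here and below we use Lemma~\ref{L:match} to put lenses from the table on $x$. By part (a), $L^+$ lies in front of $x$. If its barrier were less than $c$, it would lie behind $x$ by part (b). So its barrier is $c$. By parts (b) and (c), it remains to show that applying $L^+$, or another local lens of barrier $c$, is one of our links.

Suppose first that the table has no local lens on $x$ of barrier less than $c$. If $x$ is reduced, its successor link applies a local lens of barrier $c$, as desired. If $x$ is not reduced, then its spike is not local. So $x=e\bar e$ is covered by a spike lens, and $L^+$ gives a seed link.

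Suppose now that the table has a local lens $L^-$ on $x$ of barrier less than $c$. By part (b) it can be placed behind $x$, and then it is clear. Splicing both lenses gives an optimal sweep that passes through $L^-(x)$, $x$ and $L^+(x)$ in this order.

If the two long sides had no crossing in common, we could exchange the two steps, performing $L^+$ on the shorter curve $L^-(x)$ and undoing $L^-$ afterwards. This sweep would cost less than $c$. So the long sides overlap. If their union omitted a crossing of $x$, then the portion from $L^-(x)$ to $L^+(x)$ would be a local step containing the peak, with both ends shorter than $x$. This contradicts the choice of $x$. So the two long sides cover $x$, and $L^+$ gives a seed link.
\end{proof}

Lemma~\ref{L:links} does not yet say that its links belong to the link graph, since the source of a successor link might never be generated. Take the sequence of the lemma, or an initial part of it, and consider the following condition.
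\begin{quote}
$(\dagger)$ If the first or the last word is the source of a successor link of the sequence, then it is a root.
\end{quote}
Under this condition the whole sequence is in the link graph. To see this, note that it has at most $n$ links, and that its words are distinct because their areas are strictly monotone. Each word has only one successor, so no word is the source of two links of the sequence. Start at the source of a successor link and walk along the sequence, away from that link. We pass only successor links that point back toward us, until we reach a flip link, a seed link or an end of the sequence. In each case we are then at a root.

\begin{lemma}\label{L:complete}
After round $k\le H$, the table is $k$-complete.
\end{lemma}

\begin{proof}
We use induction on $k$. Let $(a,b)$ be a convex interval of arcs that contains a vertex, has cost $c$ with $[c]\le k$, and has $|b|<|a|$. If $a$ is not reduced, a spike lens applies to it. So assume that $a$ is reduced.

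Suppose first that some lens of slack at most $c-|a|$ has a proper subword of $a$ as its long side. By Lemma~\ref{L:match} and convexity, we can put it on $a$ inside the region. Let $F$ be an initial or final subarc of $a$ that has a crossing and avoids this long side. Splicing the lens gives an optimal sweep that begins with a local step fixing $F$ and ending at an arc shorter than $a$. Among all such steps, choose one whose end $b'$ is shortest.

We claim that deleting $F$ from $(a,b')$ gives a convex interval. Take a lens as in the definition of convexity. It can be placed in the region of $(a,b)$, and it then avoids $F$, which is on the boundary of that region. So splicing it gives another such step. By the choice of $b'$, this does not shorten $b'$, and the lens can be shrunk off $b'$. This proves the claim. The new interval contains a vertex, because $a$ is reduced and $b'$ is shorter. Its cost has constant term at most $k-1$, so the table already holds a lens as required.

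Suppose now that there is no such lens. Take the sequence of Lemma~\ref{L:links}, and stop it at the first word $b''$ that is shorter than $a$. The word $a$ is not the source of a successor link of cost at most $c$, by assumption. The word $b''$ is not the source of the last link, since it is shorter than its predecessor. So $(\dagger)$ holds, and the link graph of round $k$ contains this sequence.

The algorithm therefore finds a one-sided path from $a$ to $b''$, to the same side, of cost at most $c$. The number of times that such a path flips a vertex is the winding number of $a\overline{b''}$ around it, up to sign. So this number is the same as for our sequence, and it is at most $1$. Thus the algorithm offers a lens of slack at most $c-|a|$ whose long side is a subword of $a$. By assumption, this subword is all of $a$ and the lens is minimal. From then on the table holds a minimal lens with this long side and no greater slack.
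\end{proof}

\begin{theorem}\label{T:main}
Given an annulus with positive integer weights at most $\wmax$, a homotopy of minimum height between its boundaries can be computed deterministically in time polynomial in $n$, $m$ and $\wmax$. In particular, \textsc{Homotopy Height} with unit weights is in \PP.
\end{theorem}

\begin{proof}
If the algorithm accepts, the path that it finds expands by (P1) to a homotopy of height at most $H$. Conversely, let $h\le H$. By Theorem~\ref{T:monotone}, the convex interval $(\gamma_0,\gamma_1)$ has a cost $c$ with $[c]\le H$, or contains no vertex. Lemmas~\ref{L:complete} and~\ref{L:links} give a sequence of links from $\red(\gamma_0)$ to $\red(\gamma_1)$. Its ends are roots, so $(\dagger)$ holds and the algorithm accepts.

Every word in a link that we keep has at most $H$ letters, and so has area at most $nH$ in absolute value. So there are $O(m^2n^2H^3)$ keys. A stored lens has at most $n$ flips, each at a word with at most $H$ letters. A seed word is specified by two lenses and their offsets. Hence each link graph has polynomial size, and each round consists of polynomially many bottleneck path computations and calls to Lemma~\ref{L:realize}. Lengths and costs are polynomials in $\eta$ of degree at most $m+1$ with small integer coefficients. The total time is polynomial in $n$, $m$ and $H$. Since $h\le N\wmax$, a search over $H$ finishes the proof.
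\end{proof}

\section{Variants and approximation algorithms}\label{S:variants}

\subsection{Arbitrary weights}

Theorem~\ref{T:moves} also holds when some weights are zero: add a small amount to every weight, and let it tend to zero. This lets us extend Theorem~\ref{T:main} to nonnegative integer weights. Replace $w$ by $(N+1)w+1$. The new optimum lies between $(N+1)h$ and $(N+1)h+N$, so a homotopy that is optimal for the new weights is optimal for the old ones. Rounding in the same way handles arbitrary weights.

\begin{theorem}\label{T:fptas}
For nonnegative rational weights and any $\varepsilon>0$, a homotopy of height at most $(1+\varepsilon)h$ can be computed in time polynomial in the input size and $1/\varepsilon$.
\end{theorem}

\begin{proof}
We may assume that $\wmax>0$. Put $\theta=\varepsilon\wmax/N$, and apply Theorem~\ref{T:main} to the weights $w'(e)=\lfloor w(e)/\theta\rfloor+1$, which are at most $N/\varepsilon+1$. Let $h'$ be their optimum. Since $w\le\theta w'\le w+\theta$, the homotopy of Theorem~\ref{T:moves} shows that
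\[
\theta h'\le h+N\theta=h+\varepsilon\wmax\le(1+\varepsilon)h .
\]
The homotopy that we compute has height at most $\theta h'$ for the weights $w$.
\end{proof}

The bound on the weights enters our exact algorithm through the number of keys and the number of rounds. We do not know whether polynomially many lenses suffice for arbitrary weights.

\subsection{Homotopic Fr\'echet distance}

The problem was first posed for two paths with common endpoints that bound a disk~\cite{CL09}. It reduces to the annulus by attaching a band crossed by one heavy edge, as in the proof of Lemma~\ref{L:isotopy}. An optimal homotopy crosses that edge exactly once at all times.

In the \textsc{Homotopic Fr\'echet distance} problem of~\cite{HNSS,CMO}, the two ends of the path slide along two opposite sides of a disk. The reduction in~\cite[Proposition~13]{CMO} turns it into an annulus by adding edges of a large weight $K$, and raises the optimum by exactly $2K$.

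\begin{corollary}\label{C:frechet}
\textsc{Homotopy Height} for two paths bounding a disk, and \textsc{Homotopic Fr\'echet distance} on a disk, can be solved exactly in time polynomial in the size of the disk and its largest integer weight. For arbitrary weights, both have fully polynomial-time approximation schemes.
\end{corollary}

\begin{proof}
In both reductions, the heavy weight can be taken polynomial in the size of the disk and $\wmax$. So Theorem~\ref{T:main} gives the exact algorithms. The reductions also show that some optimal solution has polynomially many crossings on each curve, and that the optimum is at least $\wmax$. These are the two facts used in the proof of Theorem~\ref{T:fptas}. So we can round the weights of the disk first and then apply the exact algorithm.
\end{proof}

\subsection{Minimum height linear layouts}

In the \textsc{Minimum Height Linear Layout} problem, we are given an edge-weighted plane graph. We look for a homeomorphic drawing that minimizes the largest total weight of the crossings with a generic vertical line. By~\cite[Theorem~15]{CMO}, this is the problem of sweeping a disk around the graph between two boundary paths of weight zero. Adding edges of weight zero makes all cells disks and does not change the optimum. Corollary~\ref{C:frechet} therefore gives the following, which extends the theorem of Ophelders and Parsa~\cite{OP} from trees to all plane graphs.

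\begin{corollary}\label{C:layout}
\textsc{Minimum Height Linear Layout} is in \PP{} for plane graphs with unit or polynomially bounded integer weights. For arbitrary weights, it has a fully polynomial-time approximation scheme.
\end{corollary}

\end{document}
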